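\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dirac}{\boldsymbol\delta}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Ground states and their periodicity in a planar Gross--Pitaevskii model with strong soft-core interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
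The Gross--Pitaevskii equation with a soft-core repulsion is the basic model of a supersolid. Its ground states are known to be non-constant at high density. That they are periodic is an instance of the crystallization conjecture.

We prove crystallization in the plane for a $C^4$-open set of radial, finite range potentials, which contains steep smoothings of the indicator function of a disk. For every sufficiently large chemical potential, a solution with the symmetry of a triangular lattice has the least free energy per unit area among all periodic functions, of any period, and it is the only such function up to phase and rigid motions. It is also a ground state in the whole plane, and the modulus of every other ground state is locally close to it outside a set of zero density.
\medskip

\noindent{\footnotesize\textbf{AMS Subject Classification}. 35Q55, 82B10, 49J45, 52C15, 35Q89}
\end{abstract}

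\section{Introduction}

A supersolid is at the same time a superfluid and a crystal. The simplest theory of such a phase goes back to Gross \cite{Gr}. A Bose gas is described by one wave function $u$, which solves
\begin{equation}\label{GP}
-\Delta u+(w*|u|^2)u=\mu u,
\end{equation}
where $w$ is a radial pair potential and $\mu>0$ is the chemical potential. If the Fourier transform of $w$ changes sign, the constant solution is unstable for large $\mu$, and the gas is expected to form a lattice of droplets. Pomeau and Rica \cite{PR} proposed to take for $w$ a \emph{soft-core} potential, the indicator function of a ball. In the plane, simulations of this model show a triangular lattice. Smooth potentials with a flat top arise for Rydberg-dressed atoms \cite{HNP}.

Rigorous results stop short of periodicity. Aftalion, Blanc and Jerrard \cite{ABJ} studied the soft-core model in the limit of infinite interaction and related it to sphere packing. Lewin and Nam \cite{LN} developed the theory of ground states of \eqref{GP} in the whole space. They proved, for a large class of potentials whose Fourier transform changes sign, that the constant ceases to be a ground state at high density. Whether a periodic function takes its place is a case of the crystallization conjecture, for which we refer to \cite{BL}. Crystallization has been proved for certain planar systems of point particles \cite{HR,Th}, and for certain one-dimensional mean field functionals \cite{GLL}. For diffuse particles of prescribed shape, optimality among lattices is studied in \cite{BK}. We are not aware of any proof of crystallization for \eqref{GP} with a radial potential in dimension larger than one.

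In this paper we give such a proof in dimension two, when $\mu$ is \emph{large}.

\medskip

Let us introduce the setting. For a lattice $\Gamma\subset\R^2$, we identify functions and measures on the torus $T=\R^2/\Gamma$ with $\Gamma$-periodic ones on $\R^2$. The free energy of $u\in H^1(T;\mathbb C)$ is
\[
\cF(u;T)=\int_T|\nabla u|^2+\frac12(w*|u|^2)|u|^2-\mu|u|^2\,dx .
\]
We denote by $\Lambda$ the triangular lattice with spacing one. Rigid motions may include reflections. We write $w(r)$ for the value of a radial function at distance $r$ from the origin.

\begin{definition}[Soft-core potentials]\label{softcore}
Let $0<\delta<1/10$. A radial function $w_*\in C^4(\R^2)$ is a \emph{soft-core potential of edge width $\delta$} if
\[
0\le w_*\le1,\qquad w_*=1\ \text{ on }[0,1],\qquad w_*=0\ \text{ on }[1+\delta,\infty),
\]
and if, for some $a_*\in[1,1+\delta]$, the function $G(r)=r^2(1+6w_*(r))$ satisfies
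\begin{equation}\label{edge}
G(r)\ge G(a_*)+\delta^{-1}(r-a_*)^2\qquad\text{for }r\in[1,1+\delta].
\end{equation}
\end{definition}

Condition \eqref{edge} says that the best lattice spacing at $\mu=\infty$ is nondegenerate. It holds for $w_*(r)=\Theta((r-1)/\delta)$ and all small $\delta$, whenever $\Theta\in C^4(\R)$ is nonincreasing, equals $1$ on $(-\infty,0]$ and equals $(1-t)_+^5$ on $[1/2,\infty)$; see Lemma \ref{example}.

Our first main result identifies the optimal periodic state.

\begin{theorem}\label{main1}
There is an absolute constant $\delta_0>0$ with the following property. Let $w_*$ be a soft-core potential of edge width $\delta\le\delta_0$, and let $R_0\ge2$. Then there are $\gamma,\mu_0>0$ such that, if
\[
w\in C^4(\R^2)\text{ is radial},\qquad \supp w\subset B_{R_0},\qquad \|w-w_*\|_{C^4}\le\gamma,\qquad\mu\ge\mu_0,
\]
there exist $a>0$, $f_\mu\in\R$ and a positive, non-constant solution $u_\mu$ of \eqref{GP}, invariant under all symmetries of $a\Lambda$, for which
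\[
\cF(u;T)\ge f_\mu|T|\qquad\text{for every torus $T$ and every }u\in H^1(T;\mathbb C).
\]
Equality holds if and only if $u=e^{i\alpha}u_\mu\circ g$ for some $\alpha\in\R$ and some rigid motion $g$.
\end{theorem}

The threshold $\mu_0$ does not depend on the size or the shape of the torus. This allows us to pass to the whole plane. In the spirit of \cite{LN}, we call $u\in H^1_{\rm loc}\cap L^\infty(\R^2;\mathbb C)$ an \emph{infinite ground state} if no compactly supported $H^1$ perturbation of $u$ lowers the free energy. The change of free energy is well defined because $w$ has compact support. Our second main result is the following.

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, $u_\mu$ is an infinite ground state. Every infinite ground state which is periodic with respect to some lattice has the form $e^{i\alpha}u_\mu\circ g$. Moreover, there is $C=C(w,\mu)$ such that every infinite ground state $u$ satisfies
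\begin{equation}\label{surface}
\int_{S}\min\Big\{1,\ \inf_g\big\||u|-u_\mu\circ g\big\|^2_{L^2(B(x,1))}\Big\}\,dx\le C\ell
\end{equation}
for every square $S$ of side $\ell\ge1$, the infimum being over rigid motions.
\end{theorem}

Thus the deviation from the crystal grows at most like the perimeter of the square, while its area is $\ell^2$.

\medskip

The method comes from Mean Field Games. If $u>0$ solves \eqref{GP}, then $v=-2\log u$ and $m=u^2$ solve the ergodic system
\[
-\Delta v+\tfrac12|\nabla v|^2+2\mu=2\,w*m,\qquad -\Delta m-{\rm div}(m\nabla v)=0 .
\]
Cesaroni and Cirant \cite{CC} studied the system of this type associated with the Kuramoto model, for a large interaction parameter $\kappa$. They observed that, after a blow-up at the scale $\kappa^{-1/4}$, the non-monotone coupling carries the small factor $\kappa^{-1/2}$. It can then be absorbed by a weighted Poincar\'e inequality whose constant does not depend on $\kappa$. We apply this idea to each droplet, at the scale $\mu^{-1/4}$. Once the mass and the position of every droplet have been factored out, the \emph{shapes} of the droplets are weakly coupled, and a uniform Poincar\'e inequality controls them (Lemma \ref{shape}).

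Masses and positions, on the other hand, remain strongly coupled. They are governed by the interaction energy of measures, which is the usual high density limit \cite{ABJ,Su}. We show that this energy crystallizes, with a quadratic remainder. To do so we combine the mass merging of Motzkin and Straus \cite{MS}, in the random form known as dependent rounding \cite{GKPS}, with Fejes T\'oth's inequality for Voronoi cells \cite{FT}. A mere asymptotic expansion in $\mu$ would not be enough, since any error proportional to the area leaves room for a positive density of defects. We therefore compare with the exact solution $u_\mu$, and arrange that each error is either quadratic in the distance from $u_\mu$ or can be charged to a defect. The latter device is that of Theil \cite{Th}.

Some questions remain open. We do not treat the discontinuous potential of \cite{PR} itself, nor potentials of infinite range, nor dimension three. The constants $\delta_0,\gamma,\mu_0$ are not explicit. Estimate \eqref{surface} does not exclude ground states with a dislocation or a grain boundary.

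\medskip

Section \ref{secclass} deals with the interaction energy of measures. In Section \ref{secstab} we construct $u_\mu$ and prove Theorems \ref{main1} and \ref{main2}. The appendix contains a bound on the local mass, the weighted Poincar\'e inequality, and the verification of the example above.

\section{Crystalline minimizers of the interaction energy}\label{secclass}

If $\Gamma$ is replaced by a sublattice, energies and areas are multiplied by the index. In proving lower bounds we may therefore assume that $T$ is so large that all the balls we use embed in it. For a finite nonnegative measure $\nu$ on $T$, set
\[
\cI_*(\nu)=\int_T\Big(\frac12\,w_**\nu-1\Big)d\nu .
\]
We have $G(1)=7>G(1+\delta)$ and $G'(1+\delta)>0$. Hence $1<a_*<1+\delta$, $G'(a_*)=0$ and $1\le G(a_*)\le(1+\delta)^2$. Define
\[
m_*=\frac1{1+6w_*(a_*)},\qquad e_*=-\frac{m_*}{\sqrt3\,a_*^2}=-\frac1{\sqrt3\,G(a_*)},\qquad \nu_*=m_*\sum_{z\in a_*\Lambda}\dirac_z .
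\]
Then $e_*$ is the energy of $\nu_*$ per unit area, and
\begin{equation}\label{constants}
0\le1-m_*=6m_*w_*(a_*)\le3\delta,\qquad w_*'(a_*)=-\frac1{3a_*m_*}.
\end{equation}
We call \emph{crystal} any image of $\nu_*$ under a rigid motion. The local distance of $\nu$ from the crystals is
\[
D_R(x;\nu)=\inf_{\nu^\circ\text{ crystal}}\ \sup\Big\{\int\zeta\,d(\nu-\nu^\circ):\ {\rm Lip}\,\zeta\le1,\ \supp\zeta\subset B(x,R)\Big\}.
\]

\begin{definition}[Weighted packings]
A \emph{weighted packing} is a finite family of sites $X_i\in T$ with masses $m_i\ge0$, such that the mutual distances exceed $1$ and each point of $T$ is at distance at most $1$ from a site. Two sites are \emph{neighbours} if their distance is less than $3/2$.

Given a small $\tau>0$, a site $X_i$ is \emph{regular} if $|m_i-1|\le\tau$ and there is a site within $\tau$ of each vertex of some regular hexagon of side $1$ centred at $X_i$. It is \emph{interior} if it is regular together with all its neighbours. We put $t_i=m_i-m_*$, $s_{ij}=|X_i-X_j|-a_*$, and
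\[
d_i^2=t_i^2+\sum_{j\text{ neighbour of }i}s_{ij}^2\quad\text{if $X_i$ is interior},\qquad d_i^2=t_i^2+1\quad\text{otherwise}.
\]
\end{definition}

A point at distance at least $1$ from the centre and from the vertices of a regular hexagon of side $1$ is at distance at least $\sqrt3$ from the centre. So, for small $\tau$, a regular site has exactly six neighbours, and they determine its Voronoi cell.

The aim of this section is the following result.

\begin{theorem}\label{classical}
There are absolute constants $\tau,\delta_0,c>0$ such that, if $\delta\le\delta_0$, to every finite measure $\nu\ge0$ on $T$ one can associate a random weighted packing with these properties.
\begin{enumerate}
\item[(i)] $\cI_*(\nu)-e_*|T|\ge c\,\E\sum_id_i^2$.
\item[(ii)] An atom of $\nu$ whose distance from the rest of $\supp\nu$ exceeds $1$ is almost surely a site, with the same mass.
\item[(iii)] For $R\ge1$ and $\eta>0$ there is $c(R,\eta,w_*)>0$ such that $D_R(x;\nu)\ge\eta$ implies
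\[
\E\sum_{|X_i-x|<R+20}d_i^2\ge c(R,\eta,w_*).
\]
\end{enumerate}
In particular, $\cI_*(\nu)\ge e_*|T|$, with equality only for crystals.
\end{theorem}

We first put \eqref{edge} in a more convenient form.

\begin{lemma}\label{convexedge}
If $\delta\le\tau\le1/10$ and $r\in[1,1+\tau]$, then
\[
w_*(r)\ge w_*(a_*)+w_*'(a_*)(r-a_*)+\frac{(r-a_*)^2}{20\tau}.
\]
\end{lemma}

\begin{proof}
For $r\ge1+\delta$ we have $G(r)=r^2\ge G(1+\delta)+2(r-1-\delta)$. Together with \eqref{edge}, this gives $G(r)\ge G(a_*)+(r-a_*)^2/(2\tau)$ on $[1,1+\tau]$. Divide by $r^2$. The function $G(a_*)/r^2$ is convex, and it has the same tangent at $a_*$ as $1+6w_*(r)$, because $G'(a_*)=0$. Since $12r^2\le20$, the claim follows.
\end{proof}

\begin{proposition}\label{packing}
There are absolute constants $\tau,\delta_0,c>0$ such that, for $\delta\le\delta_0$, every weighted packing satisfies
\[
\cI_*\Big(\sum_im_i\dirac_{X_i}\Big)-e_*|T|\ge c\sum_id_i^2 .
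\]
\end{proposition}

\begin{proof}
In this proof $C$ denotes absolute constants, and $\delta\le\tau$. Let $V_i$ be the Voronoi cell of $X_i$. The left hand side equals $\sum_ih_i$, where
\[
h_i=\frac12(m_i-1)^2-\frac12+\frac12\sum_{j\ne i}m_im_jw_*(X_i-X_j)-e_*|V_i| .
\]

We start with a rough bound. By Fejes T\'oth's theorem \cite{FT}, every Voronoi cell of a planar set with mutual distances at least $1$ has area at least $\sqrt3/2$, with equality only for the regular hexagon of inradius $1/2$. Our cells are determined by the boundedly many sites within distance $2$, and their areas depend continuously on those sites. By compactness, $|V_i|-\sqrt3/2$ is bounded below by a positive function of $\tau$ whenever the geometric condition in the definition of a regular site fails. Dropping the pair terms, we have
\[
h_i\ge\frac12(m_i-1)^2+\frac{|V_i|-\sqrt3/2}{\sqrt3\,G(a_*)}-\delta .
\]
By \eqref{constants} we conclude that, for some $c_\tau>0$ depending only on $\tau$,
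\begin{equation}\label{rough}
h_i\ge\frac18t_i^2+c_\tau\mathbf 1_{\{X_i\text{ not regular}\}}-C\delta .
\end{equation}

Now let $X_i$ be interior. Let $r_1,\dots,r_6\in(1,1+\tau]$ be the distances to its neighbours, in cyclic order, and let $\vartheta_j$ be the angle at $X_i$ between the neighbours $j$ and $j+1$. Then
\[
|V_i|=\frac14\sum_{j=1}^6\Big(r_jr_{j+1}\tan\frac{\vartheta_j}2-\frac12(r_j-r_{j+1})^2\cot\vartheta_j\Big).
\]
Expand at $r_j=a_*$, $\vartheta_j=\pi/3$. The terms linear in the angles cancel, since $\sum\vartheta_j=2\pi$. The mixed terms are absorbed, through Young's inequality, by the strict convexity of the tangent. Hence
\[
|V_i|\ge\frac{\sqrt3}2a_*^2+\frac{a_*}{2\sqrt3}\sum_js_{ij}-C\sum_js_{ij}^2 .
\]
Moreover $m_im_j\ge1/2$, so that Lemma \ref{convexedge} and \eqref{constants} give
\begin{multline*}
m_im_jw_*(X_i-X_j)\ge w_*(a_*)\big(m_*^2+m_*(t_i+t_j)\big)+m_*^2w_*'(a_*)s_{ij}+\frac{s_{ij}^2}{40\tau}\\
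-C\delta|t_it_j|-C(|t_i|+|t_j|)|s_{ij}| .
\end{multline*}
Insert both bounds in $h_i$. The constant terms add up to zero. The coefficient of $s_{ij}$ is
\[
\frac12m_*^2w_*'(a_*)-\frac{e_*a_*}{2\sqrt3}=-\frac{m_*}{6a_*}+\frac{m_*}{6a_*}=0 .
\]
Using $m_*-1=-6m_*w_*(a_*)$ and Young's inequality, we obtain for small $\tau$
\begin{equation}\label{fine}
h_i\ge\frac12m_*w_*(a_*)\sum_j(t_j-t_i)+\frac12t_i^2+\sum_js_{ij}^2-C\tau\sum_j(t_i^2+t_j^2).
\end{equation}

Sum \eqref{fine} over the interior sites and \eqref{rough} over the others. The first term of \eqref{fine} cancels on pairs of interior sites, and is $O(\delta)$ on any other pair which occurs. Let $n_1$ be the number of sites which are not regular, and $n_2$ the number of those which are not interior. Then $n_2\le Cn_1$, and
\[
\sum_ih_i\ge\Big(\frac18-C\tau\Big)\sum_it_i^2+\sum_{i\text{ interior}}\sum_js_{ij}^2+c_\tau n_1-C\delta n_2 .
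\]
It remains to fix first $\tau$ and then $\delta_0$ small enough.
\end{proof}

The next lemma reduces general measures to packings, without any loss of energy on average.

\begin{lemma}\label{merging}
For every finite measure $\nu\ge0$ on $T$ there is a random finitely supported measure $\tilde\nu\ge0$, whose atoms are at mutual distances larger than $1$, such that $\tilde\nu(T)=\nu(T)$ and
\begin{equation}\label{moments}
\E\,\tilde\nu=\nu,\qquad \E\,(\tilde\nu\otimes\tilde\nu)=\nu\otimes\nu\quad\text{on }\{|x-y|>1\}.
\end{equation}
An atom of $\nu$ at distance larger than $1$ from the rest of $\supp\nu$ is an atom of $\tilde\nu$ with the same mass. Moreover $\E\,\cI_*(\tilde\nu)=\cI_*(\nu)$.
\end{lemma}

\begin{proof}
Partition $T$ into finitely many Borel sets of diameter at most $1$. In each set of positive mass, independently, put all the mass at one random point, distributed according to the normalized restriction of $\nu$. The resulting measure satisfies \eqref{moments}.

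As long as there are two atoms $x,y$ with $|x-y|\le1$, of masses $m,m'$, move both masses to $x$ with probability $m/(m+m')$, and to $y$ otherwise. This adds $\xi(\dirac_x-\dirac_y)$ to the measure, with $\xi$ conditionally centred. The conditional expectation of the tensor square changes by a multiple of $(\dirac_x-\dirac_y)^{\otimes2}$, which is supported on pairs at distance at most $1$. So \eqref{moments} is preserved. Each step removes an atom, hence the procedure stops. Isolated atoms are never affected.

Finally, $1-w_*$ vanishes on $[0,1]$ and the total mass does not change. Therefore \eqref{moments} implies $\E\,\cI_*(\tilde\nu)=\cI_*(\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Complete the atoms of $\tilde\nu$ to a weighted packing by adding sites of mass zero, chosen greedily from a fixed dense sequence. Then (i) and (ii) follow from Proposition \ref{packing} and Lemma \ref{merging}.

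Suppose that (iii) fails. Then there are measures $\nu_n$ with $D_R(0;\nu_n)\ge\eta$, for which $Y_n=\sum_{|X_i|<R+20}d_i^2$ tends to zero in $L^1$. When $Y_n$ is small, all the sites in $B_{R+20}$ are interior, their masses are close to $m_*$, and they form with their neighbours almost equilateral triangles of side $a_*$. The set of crystals is compact in the vague topology. So, along a subsequence, $\tilde\nu_n$ converges in law on $B=B_{R+15}$ to a random crystal $\nu^\circ$. Since $\tilde\nu_n(B)^2\le C(1+Y_n)$, we can pass to the limit in \eqref{moments}. We find that, on $B$, $\nu_n$ converges to $\nu=\E\,\nu^\circ$, and that $\nu\otimes\nu=\E(\nu^\circ\otimes\nu^\circ)$ on $\{|x-y|>1\}$. Consequently,
\begin{equation}\label{integral}
x,y\in B\cap\supp\nu,\quad|x-y|>1\qquad\Longrightarrow\qquad|x-y|^2\in a_*^2\Z .
\end{equation}

Almost surely $B\cap\supp\nu^\circ\subset\supp\nu$. Let $L$ be the support of one such realization, and take $x\in B_{R+5}\cap\supp\nu$. Choose a triangle of $L$ of side $a_*$ whose vertices are at distance between $2$ and $6$ from $x$. Call them $z$, $z+v_1$, $z+v_2$, and write $x=z+\alpha v_1+\beta v_2$. By \eqref{integral}, the numbers
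\[
\alpha^2+\alpha\beta+\beta^2,\qquad2\alpha+\beta,\qquad\alpha+2\beta
\]
are integers. The last two conditions give $\alpha=k/3$ and $\beta=\alpha+l$, with $k,l\in\Z$. The first one then reads $k^2/3+kl+l^2\in\Z$, so $3$ divides $k$. Thus $x\in L$.

Almost every realization of $\nu^\circ$ therefore shares a triangle of side $a_*$ with $L$, and hence has support $L$. So $\nu$ coincides with a crystal on $B$. This contradicts $D_R(0;\nu_n)\ge\eta$.

For the last assertion, equality forces $D_R(0;\nu)=0$ for all $R$, as we see by applying (i) and (iii) on finite covers of $T$. We conclude by the compactness of the set of crystals.
\end{proof}

We shall also need that the sites of a crystal are nondegenerate wells of its own potential.

\begin{lemma}\label{wells}
If $\delta_0$ is small enough, $W_*=w_**\nu_*-1$ vanishes on $a_*\Lambda$, and $W_*(\xi)\ge c\,\dist(\xi,a_*\Lambda)^2$ for some $c>0$.
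\end{lemma}

\begin{proof}
The first claim is the definition of $m_*$. Let $\xi$ lie in the Voronoi cell of $0$, so that $w_*(\xi)=1$. Then
\[
W_*(\xi)\ge m_*\sum_z\big(w_*(\xi-z)-w_*(a_*)\big),
\]
where $z$ runs over the six neighbours of $0$. If $|\xi-z|\le1$ for some $z$, this is at least $1/2$. Otherwise, the closest $z$ satisfies $1<|\xi-z|^2\le a_*^2-2a_*|\xi|/\sqrt3$, and so $|\xi|\le3\delta$. The numbers $s_z=|\xi-z|-a_*$ then satisfy $\sum s_z=O(|\xi|^2)$ and $\sum s_z^2=3|\xi|^2+O(|\xi|^3)$. The claim follows from Lemma \ref{convexedge} with $\tau=4\delta$.
\end{proof}

\section{Global stability of the crystalline solution}\label{secstab}

Fix $w_*$ and $R_0$ as in Theorem \ref{main1}. Set $\eps=\mu^{-1/2}$ and $u=\sqrt\mu\,\psi$. Then $\cF(u;T)=\mu^2\cE(\psi;T)$, where
\[
\cE(\psi;T)=\eps^2\int_T|\nabla\psi|^2+\cI(|\psi|^2),\qquad\cI(\rho)=\int_T\Big(\frac12\,w*\rho-1\Big)d\rho .
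\]
Throughout this section $\eps$ and $\|w-w_*\|_{C^4}$ are small. The symbol $o(1)$ denotes quantities which tend to zero with them, uniformly in $T$ and $\psi$. Unless otherwise stated, the constants $c,C$ depend only on $w_*$ and $R_0$. By Lemma \ref{massbound}, $\cE$ is coercive on every torus, and there is a constant $M$ such that its minimizers satisfy
\begin{equation}\label{M}
\int_{B(x,1)}|\psi|^2\le M\qquad\text{for all }x .
\end{equation}

We begin by constructing the crystalline solution. Minimize the ratio $\cE(\psi;T_s)/|T_s|$, where $T_s=\R^2/s\Lambda$, over all $s\in[0.9a_*,1.1a_*]$ and all $\psi\ge0$ invariant under the symmetries of $s\Lambda$. The direct method gives a minimizer $(a,\varphi)$. Let $e$ be the minimum value and $H$ the Voronoi hexagon of $0$ in $a\Lambda$. Put
\[
\bar m=\int_H\varphi^2,\qquad W=w*\varphi^2-1 .
\]

\begin{lemma}\label{periodic}
We have $a=a_*+o(1)$, $\bar m=m_*+o(1)$, $e=e_*+o(1)$, and $\varphi^2$ converges vaguely to $\nu_*$. Moreover $\varphi>0$, $-\eps^2\Delta\varphi+W\varphi=0$ in $\R^2$, and $\partial_n\varphi=0$ on $\partial H$.
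\end{lemma}

\begin{proof}
Mollifications of $\nu_*$ as competitors give $e\le e_*+o(1)<0$. By coercivity $\bar m$ is bounded. Along a subsequence, $a\to a'$ and $\varphi^2\to\nu$ vaguely, with $\cI_*(\nu)\le e_*|T_{a'}|$. By Theorem \ref{classical}, $\nu$ is a crystal and $e\to e_*$. Since $\nu$ is $a'\Lambda$-periodic and $a'\le1.1a_*$, we get $a'=a_*$, and $\nu$ is a translate of $\nu_*$. Being invariant under the rotation by $\pi/3$ about $0$, it is $\nu_*$.

The function $W$ has the symmetries of $\varphi$, so criticality among symmetric functions gives the equation. Positivity follows from the strong maximum principle. The reflection across each side of $H$ is a symmetry of $a\Lambda$, whence the Neumann condition.
\end{proof}

For $v\in H^1(H)$ define
\[
Q(v)=\int_H\eps^2|\nabla v|^2+Wv^2=\eps^2\int_H\Big|\nabla\frac v\varphi\Big|^2\varphi^2,\qquad
\|v\|_\eps^2=\int_H\eps^2|\nabla v|^2+(|\xi|^2+\eps)v^2 .
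\]
The blow-up at the scale $\sqrt\eps=\mu^{-1/4}$ yields the following estimates, which are proved in the appendix.

\begin{theorem}[Weighted Poincar\'e inequality]\label{poincare}
We have $|W(\xi)|\le C(|\xi|^2+\eps)$, $|\nabla W(\xi)|\le C|\xi|$ and $\|\varphi\|_\eps^2\le C\eps$. Moreover,
\[
\|r\|_\eps^2\le C\,Q(r)\qquad\text{for all }r\in H^1(H)\text{ with }\int_Hr\varphi=0 .
\]
\end{theorem}

\medskip

Let now $\psi\ge0$ be any function in $H^1(T)$ satisfying \eqref{M}, and let $\rho=\psi^2$. We split $T$ into a defective region and a union of cells, each containing one droplet.

Fix a patch $P$, consisting of the points of $\Lambda$ in a regular hexagon centred at $0$, with vertices in $\Lambda$ and sides along nearest neighbour directions, which contains $B_{R_0+5}$. Put $R=10\,{\rm diam}\,P$. Let $\eta>0$ be small. It will be fixed in Lemma \ref{shape}, and constants called $C$ do not depend on it. We take $\eps$ and $\|w-w_*\|_{C^4}$ so small that $\sqrt\eps$, $|a-a_*|$ and $|\bar m-m_*|$ are at most $\eta$.

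\smallskip

\emph{Defects.} Let $\cB=\{x\in T:D_R(x;\rho)>\eta\}$, and let $n$ be the cardinality of a maximal $1$-separated subset of $\cB$. The set of points within distance $5R$ of $\cB$ is covered by $Cn$ unit balls.

\smallskip

\emph{Centres.} Fix a smooth, radial, nonincreasing $k\ge0$, supported in $B_{1/3}$, with $k(x)=1-|x|^2/2$ on $B_{1/10}$. A \emph{centre} is a critical point of $k*\rho$ at which $k*\rho>m_*k(1/20)$. If $x\notin\cB$, then $k*\rho$ is $C\eta$-close in $C^2(B(x,R-1))$ to $k*\nu^\circ$, for some crystal $\nu^\circ$. The latter function is a concave quadratic within distance $1/15$ of each site, and is at most $m_*k(1/15)$ elsewhere. Hence, in $B(x,R-2)$, there is exactly one centre near each site of $\nu^\circ$, at distance at most $C\eta$ from it, and there are no other centres. Joining centres at distance less than $3/2$, we obtain there a triangulation isomorphic to that of $\Lambda$.

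A centre $X_i$ is \emph{admissible} if $\dist(X_i,\cB)>2R$, and \emph{inner} if $\dist(X_i,\cB)>4R$. At most $Cn$ admissible centres are not inner.

\smallskip

\emph{Cells.} The centres around an admissible $X_i$ can be labelled $X_{i,z}$, $z\in P$, with $X_{i,0}=X_i$. The labelling is unique up to the symmetries of $P$. Let $y_i$ be the map which is affine on each triangle of $aP$ and sends $az$ to $X_{i,z}$. Set
\[
C_i=y_i(H),\qquad m_i=\int_{C_i}\rho .
\]
In each triangle at $X_i$, the cell $C_i$ is the part where the barycentric coordinate of $X_i$ is the largest. So the cells do not depend on the labelling and do not overlap. The complement $O$ of their union lies within distance $2R+2$ of $\cB$. Testing $\rho-\nu^\circ$ against a bump function, and against a cut-off of $\dist(\cdot,\supp\nu^\circ)$, gives
\begin{equation}\label{close}
|m_i-\bar m|+\int_{C_i}|x-X_i|\,\rho\le C\eta .
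\end{equation}

\emph{Strain.} If $X_i$ is inner, all the $X_{i,z}$ are admissible. We denote their masses by $m_{i,z}$ and set
\[
\sigma_i^2=\sum_{z\in P}(m_{i,z}-\bar m)^2+\sum_{\{z,z'\}\text{ edge of }P}\big(|X_{i,z}-X_{i,z'}|-a\big)^2 .
\]
For the other admissible centres we set $\sigma_i=\eta$. In both cases $\sigma_i\le C\eta$. The side lengths of an almost equilateral triangle determine it, up to a rigid motion, in a Lipschitz way, and the triangles of $P$ are connected through edges. Hence there is a rigid motion $g_i$ with
\begin{equation}\label{rigid}
g_i(0)=X_i,\qquad|\nabla y_i-\nabla g_i|\le C\sigma_i .
\end{equation}

\emph{Shape.} We measure the shape of the droplet in $C_i$ by $N_i^2=Q(\psi\circ y_i)$.

\medskip

The main estimate of this section is the following.

\begin{proposition}\label{key}
There is $c>0$ such that, if $\eps$ and $\|w-w_*\|_{C^4}$ are small enough, every $\psi\ge0$ as above satisfies
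\[
\cE(\psi;T)-e|T|\ge c\Big(n+\sum_{i\text{ inner}}\sigma_i^2+\sum_{i\text{ admissible}}N_i^2\Big).
\]
\end{proposition}

The proof consists of three lemmata. We first replace each droplet by a deformed copy of $\varphi$. Define
\[
\bar\psi=\sqrt{b_i}\;\varphi\circ y_i^{-1}\ \text{ on }C_i,\qquad\bar\psi=\psi\ \text{ on }O,\qquad\bar\rho=\bar\psi^2,
\]
where $b_i>0$ is determined by $\int_{C_i}\bar\rho=m_i$. The function $\bar\psi$ may jump from one cell to the next, and we set
\[
\bar\cE=\eps^2\sum_i\int_{C_i}|\nabla\bar\psi|^2+\cI(\bar\rho)-e|T| .
\]

\begin{lemma}\label{shape}
If $\eta$ is small enough, then, with sums over the admissible centres,
\[
\cE(\psi;T)-e|T|\ge\bar\cE+\frac12\sum_iN_i^2-C\sqrt\eps\sum_i\sigma_i^2 .
\]
\end{lemma}

\begin{proof}
Let $\omega_i=(\rho-\bar\rho)\mathbf 1_{C_i}$. We drop the kinetic energy in $O$ and expand the quadratic functional $\cI$ at $\bar\rho$. This gives
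\begin{equation}\label{expand}
\cE(\psi;T)-e|T|-\bar\cE\ge\sum_iZ_i+\frac12\sum_{i,j}\int(w*\omega_j)\,\omega_i,
\end{equation}
where
\[
Z_i=\eps^2\int_{C_i}\big(|\nabla\psi|^2-|\nabla\bar\psi|^2\big)+\int(w*\bar\rho-1)\,\omega_i .
\]
We fix $i$, and omit it from $y,g,b,\sigma,N$. Put $J=|\det\nabla y|$ and $v=\psi\circ y$.

\smallskip

\emph{Step 1: second moments.} Write $v=t\varphi+r$ on $H$, with $\int_Hr\varphi=0$. By \eqref{close}, $t$ and $b$ are bounded. By Lemma \ref{periodic}, $Q(r)=Q(v)=N^2$, so Theorem \ref{poincare} gives $\|r\|_\eps\le CN$. Set $p=\sqrt\eps N+N^2$. From $b\int_HJ\varphi^2=\int_HJv^2$ we get
\[
\eps|b-t^2|\le C\eps\big(\|r\|_{L^2}+\|r\|_{L^2}^2\big)\le Cp .
\]
Since $\|\varphi\|_\eps^2\le C\eps$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{second}
\int_H(|\xi|^2+\eps)\,|v^2-b\varphi^2|+\eps^2\int_H|\nabla v\otimes\nabla v-b\,\nabla\varphi\otimes\nabla\varphi|\le Cp .
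\end{equation}
Together with \eqref{close} and $\eps\le\eta$, this shows that $\int|x-X_i|^2|\omega_i|\le C\min\{p,\eta\}$.

\smallskip

\emph{Step 2: the coupling is weak.} We claim that, for every $\zeta\in C^2$,
\begin{equation}\label{weak}
\Big|\int\zeta\,\omega_i\Big|\le Cq_i\|\zeta\|_{C^2(B(X_i,1))},\qquad q_i=\sqrt\eps\,\sigma+\min\{p,\eta\}.
\end{equation}
Indeed, $\int\omega_i=0$, and
\[
\zeta(x)=\zeta(X_i)-\nabla\zeta(X_i)\cdot\nabla k(x-X_i)+O\big(\|\zeta\|_{C^2}|x-X_i|^2\big).
\]
The function $k(\cdot-X_i)$ is supported in $C_i$, and $\int\nabla k(x-X_i)\rho=0$ because $X_i$ is a centre. On the other hand,
\[
\int\nabla k(x-X_i)\,\bar\rho=b\int_H\nabla k(y(\xi)-X_i)\,J\varphi^2 .
\]
This integral vanishes by symmetry if $y$ and $J$ are replaced by $g$ and $1$. By \eqref{rigid}, it is therefore $O(\sigma\int_H|\xi|\varphi^2)=O(\sqrt\eps\,\sigma)$. This proves \eqref{weak}.

Applying \eqref{weak} in both variables, we find $|\int(w*\omega_j)\omega_i|\le Cq_iq_j$. For each $i$, only boundedly many $j$ contribute. So the double sum in \eqref{expand} is bounded in absolute value by
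\begin{equation}\label{double}
C\sum_iq_i^2\le C\sum_i\big(\eps\sigma_i^2+(\eps+\eta)N_i^2\big).
\end{equation}

\emph{Step 3: one cell.} Let $V=w*\bar\rho-1-W\circ g^{-1}=w*(\bar\rho-\varphi^2\circ g^{-1})$. Then
\begin{equation}\label{V}
\|V\|_{C^2(B(X_i,1))}\le C\sigma .
\end{equation}
To see this, suppose first that $X_i$ is inner. On $B(X_i,R_0+1)$, the measure $\bar\rho$ is the image under $y$ of $\varphi^2$ multiplied by a factor $1+O(\sigma)$, and $|y-g|\le C\sigma$. Since $w\in C^3$, \eqref{V} follows. If $X_i$ is not inner, then $\sigma=\eta$. In this case $\bar\rho$, $\rho$ and $\varphi^2\circ g^{-1}$ are all $C\eta$-close to the same crystal when tested against $1$-Lipschitz functions supported in that ball, by \eqref{close}, \eqref{rigid} and $\int_H|\xi|\varphi^2\le C\eta$. Again \eqref{V} follows.

With $A=J(\nabla y)^{-1}(\nabla y)^{-T}$, a change of variables gives
\[
Z_i=\eps^2\int_HA:(\nabla v\otimes\nabla v-b\,\nabla\varphi\otimes\nabla\varphi)+\int_HW(g^{-1}\circ y)\,J\,(v^2-b\varphi^2)+\int V\omega_i .
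\]
By \eqref{rigid} and Theorem \ref{poincare}, $|A-I|\le C\sigma$ and $|W(g^{-1}\circ y)J-W|\le C\sigma(|\xi|^2+\eps)$. Using \eqref{second}, \eqref{weak}, \eqref{V} and $Q(\varphi)=0$, we obtain
\[
Z_i\ge Q(v)-bQ(\varphi)-C\sigma(p+q_i)\ge(1-C\eta-C\sqrt\eps)N^2-C\sqrt\eps\,\sigma^2 .
\]
We insert this and \eqref{double} in \eqref{expand}, and take $\eta$ small.
\end{proof}

From now on $\eta$ is fixed, so small that also adjacent admissible centres are at distance larger than $(1+a_*)/2$. We next collapse each droplet to a point, and rescale so that $(a,\bar m)$ becomes $(a_*,m_*)$. Put
\[
\nu=\sum_im_i\dirac_{X_i}+\rho\mathbf 1_O,\qquad\lambda=\frac{a_*}a,\qquad\theta=\frac{m_*}{\bar m}.
\]
Let $\nu'$ be $\theta$ times the image of $\nu$ under $x\mapsto\lambda x$. It is a measure on the dilated torus $T'$. With $w_\lambda=w_*(\lambda\,\cdot)$, its excess energy is
\[
\cE'=\cI_*(\nu')-e_*|T'|=\int_T\Big(\frac{\theta^2}2\,w_\lambda*\nu-\theta\Big)d\nu-e_*\lambda^2|T| .
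\]

\begin{lemma}\label{compare}
We have $|\bar\cE-\cE'|\le o(1)\big(n+\sum_{i\text{ inner}}\sigma_i^2\big)$.
\end{lemma}

\begin{proof}
Split the outer integrals and the areas, in both $\bar\cE$ and $\cE'$, into the contributions of the cells and of $O$. Local masses are bounded, and $\int_{C_i}|x-X_i|\bar\rho\le C\sqrt\eps$. So $w*\bar\rho$ and $\theta^2w_\lambda*\nu$ are uniformly Lipschitz and differ by $o(1)$. The kinetic energy of $\bar\psi$ in a cell is $O(\eps)$, and $e-e_*\lambda^2=o(1)$. Hence $O$ and the cells which are not inner contribute $o(1)\,n$ to $\bar\cE-\cE'$.

\smallskip

\emph{Step 1: the contribution of an inner cell.} It equals $h((X_{i,z},m_{i,z})_{z\in P})$, where $h=h^1-h^2$ is defined as follows. Given $(x_z,m_z)_{z\in P}$ close to the reference configuration $(az,\bar m)_{z\in P}$, let $y$ be the piecewise affine map with $y(az)=x_z$. For $z$ not on the boundary of $P$, let $\pi_z$ be the probability density on $y(H+az)$ proportional to $\varphi^2\circ y^{-1}$. With sums over such $z$,
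\begin{align*}
h^1&=m_0\,\eps^2\int_{y(H)}|\nabla\sqrt{\pi_0}|^2+\frac12\sum_zm_0m_z\int(w*\pi_z)\,\pi_0-m_0-e\,|y(H)|,\\
h^2&=\frac{\theta^2}2\sum_zm_0m_z\,w_\lambda(x_0-x_z)-\theta m_0-e_*\lambda^2|y(H)| .
\end{align*}
The function $h$ has three properties.

(a) It is invariant under rigid motions of the $x_z$, and under relabelling by the symmetries of $P$. This holds because $w$ and $w_*$ are radial and $\varphi$ is symmetric.

(b) Its $C^2$ norm on a fixed neighbourhood of the reference configuration is $o(1)$. Indeed, pull all integrals back by $y$. The Jacobian matrices are piecewise constant and depend smoothly on $x=(x_z)$, so the kinetic term is $O(\eps)$ in $C^2$. For $\xi\in H+az$, the vector $y(\xi)-x_z$ is linear in $x$, with coefficients $O(|\xi-az|)$. Since $w\in C^3$, it follows that
\[
\Big\|\int(w*\pi_z)\,\pi_0-w(x_0-x_z)\Big\|_{C^2}\le C\int_H|\xi|\varphi^2\le C\sqrt\eps .
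\]
Finally $w-\theta^2w_\lambda=o(1)$ in $C^2$, $\theta=1+o(1)$ and $e-e_*\lambda^2=o(1)$.

(c) The function $(s,m)\mapsto h((sz,m)_{z\in P})$ vanishes at $(a,\bar m)$ together with its gradient. Indeed, on these configurations $h^1=\cE(\psi_{s,m};T_s)-e|T_s|$, where $\psi_{s,m}$ is a multiple of a dilation of $\varphi$. This is nonnegative by the definition of $e$. Likewise $h^2\ge0$ by Theorem \ref{classical}. Both vanish at $(a,\bar m)$, which is therefore an interior minimum point of each.

\smallskip

\emph{Step 2: the linear terms cancel.} Consider the differentials of the edge lengths of $P$ at the reference configuration. Their common kernel consists of the infinitesimal rigid motions, and by (a) the differential of $h$ vanishes on it. So the differential of $h$ in the positions is a linear combination of those of the edge lengths. By (b), the coefficients can be taken to be $o(1)$. By (a), we may average them over the symmetries of $P$. Taylor's formula, applied after composing with $g_i^{-1}$, now gives for every inner centre
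\begin{equation}\label{taylor}
h=\sum_{\{z,z'\}\text{ edge}}\alpha_{zz'}\big(|X_{i,z}-X_{i,z'}|-a\big)+\sum_z\beta_z(m_{i,z}-\bar m)+o(1)\,\sigma_i^2 .
\end{equation}
The coefficients $\alpha_{zz'},\beta_z=o(1)$ do not depend on $i$ and are invariant under the symmetries of $P$. By (c), $\sum\alpha_{zz'}=0$ and $\sum\beta_z=0$.

Sum \eqref{taylor} over the inner centres. Consider an edge of the triangulation at distance larger than $5R$ from $\cB$. All the centres whose patch contains it are inner. They lie in one ball of radius $R-2$ in which the triangulation is that of $\Lambda$. By the invariance of the coefficients, we may use for all of them translates of a single labelling. The total coefficient of the edge is then the sum of the $\alpha_{zz'}$ over the edges of $P$ in one of the three lattice directions. By symmetry, this is $\frac13\sum\alpha_{zz'}=0$. In the same way, the mass of a centre at distance larger than $5R$ from $\cB$ has total coefficient $\sum\beta_z=0$. At most $Cn$ other edges and centres occur, and each contributes $o(1)$.
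\end{proof}

\begin{lemma}\label{peierls}
There is $c>0$ such that $\cE'\ge c\big(n+\sum_{i\text{ inner}}\sigma_i^2\big)$.
\end{lemma}

\begin{proof}
We apply Theorem \ref{classical} to $\nu'$. If $x\in\cB$, then $\nu=\rho$ on $B(x,2R-2)$. Since $\lambda,\theta=1+o(1)$ and \eqref{M} holds, we get $D_R(\lambda x;\nu')\ge\eta/2$. We sum (iii) over the $n$ separated points of $\cB$. The corresponding balls have bounded overlap, so $\E\sum d_j^2\ge cn$.

Let $X_i$ be inner. On $B(\lambda X_i,R/2)$, the measure $\nu'$ consists of the atoms $\theta m_j\dirac_{\lambda X_j}$, at mutual distances larger than $1$. By (ii) they are sites of the random packing. There is no other site near the patch of $X_i$, because every point there is at distance less than $1$ from one of these atoms. Now
\[
\theta m_j-m_*=\theta(m_j-\bar m),\qquad\lambda|X_j-X_l|-a_*=\lambda\big(|X_j-X_l|-a\big).
\]
Hence $\sigma_i^2\le C\sum d_j^2$ almost surely, the sum being over the patch of $X_i$. If some site of the patch is not interior, this is trivial. Each site belongs to boundedly many patches, so $\sum_{i\text{ inner}}\sigma_i^2\le C\,\E\sum d_j^2$. We conclude by (i).
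\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The admissible centres which are not inner contribute at most $Cn$ to $\sum\sigma_i^2$. So Lemmata \ref{shape}, \ref{compare} and \ref{peierls} give
\[
\cE(\psi;T)-e|T|\ge(c-o(1))\Big(n+\sum_{i\text{ inner}}\sigma_i^2\Big)+\frac12\sum_iN_i^2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{distance}
Under the assumptions of Proposition \ref{key}, there is $c_\eps>0$, independent of $T$ and $\psi$, such that
\[
\cE(\psi;T)-e|T|\ge c_\eps\int_T\min\Big\{1,\ \inf_g\|\psi-\varphi\circ g\|^2_{L^2(B(x,1))}\Big\}\,dx .
\]
\end{corollary}

\begin{proof}
The points within distance $5R$ of $\cB$ contribute at most $Cn$ to the integral. For any other $x$, the ball $B(x,1)$ is covered by inner cells $C_j$ in the patch of the centre $X_i$ closest to $x$. By Theorem \ref{poincare}, $\psi$ is within $CN_j/\sqrt\eps$ of a nonnegative multiple of $\bar\psi$ in $L^2(C_j)$. Since $\psi$ and $\bar\psi$ have the same norm there, $\|\psi-\bar\psi\|_{L^2(C_j)}\le CN_j/\sqrt\eps$. Moreover $\|\bar\psi-\varphi\circ g_i^{-1}\|_{L^2(B(x,1))}\le C_\eps\sigma_i$, because $\varphi$ is Lipschitz. It remains to integrate in $x$ and apply Proposition \ref{key}.
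\end{proof}

We can now prove the two main results.

\begin{proof}[Proof of Theorem \ref{main1}]
Put $u_\mu=\sqrt\mu\,\varphi$ and $f_\mu=\mu^2e$. By Lemma \ref{periodic}, $u_\mu$ is a positive, non-constant solution of \eqref{GP}. Let $T$ be any torus and let $\psi$ minimize $\cE(\cdot\,;T)$. Then $|\psi|$ is also a minimizer, and it satisfies \eqref{M}. Proposition \ref{key}, applied to $|\psi|$ on a finite cover of $T$, gives $\min\cE(\cdot\,;T)\ge e|T|$.

Suppose that $\cE(\psi;T)=e|T|$. Then $\psi$ is a minimizer, and for $|\psi|$ we have $n=0$ and $\sigma_i=N_i=0$ for all $i$. So $\cB$ is empty and all triangles are equilateral of side $a$. The centres thus form a rigid copy of $a\Lambda$. In each cell, $|\psi|$ is a multiple of the corresponding copy of $\varphi$ and has mass $\bar m$. Hence $|\psi|=\varphi\circ g$ for a rigid motion $g$. Finally, $\int|\nabla\psi|^2=\int|\nabla|\psi||^2$ and $|\psi|>0$, so the phase of $\psi$ is constant. Conversely, $e^{i\alpha}\varphi\circ g$ has mean energy $e$ on every torus on which it is defined.
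\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Consider a compactly supported perturbation of $u_\mu$. For a large integer $l$, we can repeat it periodically with respect to $la\Lambda$ so that the copies do not interact. The change of free energy is then the change of $\cF(\cdot\,;T_{la})$, which is nonnegative by Theorem \ref{main1}. So $u_\mu$ is an infinite ground state.

Let $u=\sqrt\mu\,\psi$ be any infinite ground state. In the rest of the proof, constants may depend on $w$ and $\mu$. The function $u$ is a bounded solution of \eqref{GP}. By Lemma \ref{massbound}, $\psi$ satisfies \eqref{M} and is bounded in $H^1$ on unit balls, by a constant independent of $u$. We may assume that $S$ has side $\ell\ge10$. Let $0\le\chi\le1$ be a $1$-Lipschitz function which vanishes outside $S$ and within distance $1$ of $\partial S$, and equals $1$ at the points of $S$ at distance at least $2$ from $\partial S$. We compare $\psi$ with $(1-\chi)\psi+\chi\varphi$. The strip of width $R_0+2$ around $\partial S$ contributes $O(\ell)$, so
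\begin{equation}\label{upper}
\int_S\eps^2|\nabla\psi|^2+\frac12(w*|\psi|^2)|\psi|^2-|\psi|^2\le e\ell^2+C\ell .
\end{equation}
If $\psi$ is periodic, we divide by $\ell^2$ and let $\ell\to\infty$. We find that $u$ is a case of equality in Theorem \ref{main1}.

In general, extend $\chi|\psi|$ periodically from $S$ to the plane. This function satisfies \eqref{M}, and by \eqref{upper} its energy on the square torus of side $\ell$ is at most $e\ell^2+C\ell$. It coincides with $|\psi|$ in $S$ outside a strip of area $O(\ell)$. Corollary \ref{distance} now gives \eqref{surface}.
\end{proof}

\appendix
\section{A mass bound, the weighted Poincar\'e inequality, and an example}

\begin{lemma}\label{massbound}
Let $\eps\le1$, and let $\gamma=\|w-w_*\|_{C^4}$ be small enough.
\begin{enumerate}
\item[(i)] On every torus, $\int_T(w*\rho)\,d\rho\ge c\,\rho(T)^2/|T|$ for all measures $\rho\ge0$. Hence $\cE(\cdot\,;T)$ has a minimizer.
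\item[(ii)] There is $M=M(w_*,R_0)$ such that every $\psi\in H^1_{\rm loc}(\R^2;\mathbb C)$ which solves $-\eps^2\Delta\psi+(w*|\psi|^2-1)\psi=0$, and has $K=\sup_x\int_{B(x,1)}|\psi|^2<\infty$, satisfies $K\le M$ and $\eps^2\int_{B(x,1)}|\nabla\psi|^2\le C$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k_0=\mathbf 1_{B_{1/2}}*\mathbf 1_{B_{1/2}}$. Then $w_*\ge k_0$, and $|w-w_*|$ is at most $C\gamma$ times a fixed finite sum of translates of $k_0$. By the Cauchy--Schwarz inequality, each translate contributes at most $\int_T(k_0*\rho)\,d\rho=\int_T\rho(B(x,1/2))^2dx$. So, for small $\gamma$,
\[
\int_T(w*\rho)\,d\rho\ge\frac12\int_T\rho(B(x,1/2))^2dx\ge c\,\frac{\rho(T)^2}{|T|} .
\]

(ii) Let $0\le\chi\le1$ be a smooth cut-off supported in $B(x,1/2)$ and equal to $1$ on $B(x,1/4)$. Put $m=\int\chi^2|\psi|^2\le K$. Testing the equation with $\chi^2\bar\psi$, where the bar here denotes complex conjugation, we get
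\[
\eps^2\int|\nabla(\chi\psi)|^2+\int(w*|\psi|^2-1)\chi^2|\psi|^2=\eps^2\int|\nabla\chi|^2|\psi|^2\le CK .
\]
On the support of $\chi$ we have $w*|\psi|^2\ge m-C\gamma K$. Thus
\[
\eps^2\int|\nabla(\chi\psi)|^2+m^2\le C\gamma K^2+CK .
\]
Since $K\le C\sup_xm$, it follows that $K^2\le C\gamma K^2+CK$. For small $\gamma$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
We use the harmonic approximation, as in \cite{Si}. By Lemma \ref{periodic}, $W\to W_*$ in $C^2_{\rm loc}$. By the sixfold symmetry, $\nabla W(0)=0$ and $D^2W_*(0)=2c_0^2I$, and $c_0>0$ by Lemma \ref{wells}. The same lemma then gives
\begin{equation}\label{quadratic}
c|\xi|^2\le W(\xi)-W(0)\le C|\xi|^2\quad\text{on }H .
\end{equation}
The upper bound holds in the whole plane, as does $|\nabla W(\xi)|\le C|\xi|$, because $D^2W$ is bounded.

The rescaled potentials $U(x)=\eps^{-1}\big(W(\sqrt\eps\,x)-W(0)\big)$ converge locally uniformly to $c_0^2|x|^2$, and $U\ge c|x|^2$ on $\eps^{-1/2}H$. Let $\kappa_1\le\kappa_2$ be the first two Neumann eigenvalues of $-\Delta+U$ on $\eps^{-1/2}H$. The first two eigenvalues of $-\Delta+c_0^2|x|^2$ on $\R^2$ are $2c_0$ and $4c_0$. Using truncated Hermite functions as test functions, we get $\kappa_1\le2c_0+o(1)$ and $\kappa_2\le4c_0+o(1)$. The corresponding orthonormal eigenfunctions are bounded in $H^1$ and have bounded second moments. Extended by zero, they converge along subsequences in $L^2(\R^2)$ to orthonormal eigenfunctions of the limit operator. Therefore $\kappa_1=2c_0+o(1)$ and $\kappa_2=4c_0+o(1)$.

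The first two eigenvalues of $Q$ are $W(0)+\eps\kappa_1$ and $W(0)+\eps\kappa_2$. The first is $0$, since $\varphi$ is a positive Neumann eigenfunction. Hence $|W(0)|\le C\eps$, and $Q(r)\ge c_0\eps\int_Hr^2$ whenever $\int_Hr\varphi=0$. By \eqref{quadratic},
\[
\|v\|_\eps^2\le C\Big(Q(v)+\eps\int_Hv^2\Big)\qquad\text{for all }v\in H^1(H).
\]
Taking $v=\varphi$ and $v=r$ completes the proof.
\end{proof}

\begin{lemma}\label{example}
Let $\Theta\in C^4(\R)$ be nonincreasing, equal to $1$ on $(-\infty,0]$ and to $(1-t)_+^5$ on $[1/2,\infty)$. For all small $\delta$, $w_*(r)=\Theta((r-1)/\delta)$ is a soft-core potential of edge width $\delta$.
\end{lemma}

\begin{proof}
Only \eqref{edge} needs a proof. On $[1,1+\delta/2]$ we have $G\ge1+6/32$, while $G(1+\delta)=(1+\delta)^2$. So, for small $\delta$, the minimum point $a_*$ lies in $(1+\delta/2,1+\delta)$, and \eqref{edge} holds on $[1,1+\delta/2]$. On the remaining interval put $x=(1+\delta-r)/\delta\in[0,1/2]$. There
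\[
G=r^2(1+6x^5),\qquad G'=2r(1+6x^5)-\frac{30r^2x^4}\delta,\qquad G''\ge\frac{60x^3}{\delta^2}.
\]
The equation $G'(a_*)=0$ shows that the value $x_*$ of $x$ at $a_*$ satisfies $x_*^4\ge\delta/20$. On the half of the segment from $a_*$ to $r$ which is closer to $a_*$, we have $x\ge x_*/2$. Taylor's formula gives $G(r)-G(a_*)\ge c\,\delta^{-5/4}(r-a_*)^2$, which implies \eqref{edge} for small $\delta$.
\end{proof}

\end{document}
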